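\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\R}{\mathbb R}
\newcommand{\CD}{\mathcal D}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CR}{\mathcal R}
\newcommand{\CK}{\mathcal K}
\newcommand{\CN}{\mathcal N}
\newcommand{\fh}{\mathfrak h}
\newcommand{\sA}{\mathsf A}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sP}{\mathsf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\les}{\lesssim}
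\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{\bfseries Nonlinear Schr\"odinger equations with spatial white noise potential on $\R^3$: critical power and optimal localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove global well-posedness of energy solutions for the defocusing nonlinear Schr\"odinger equation with white noise potential on $\R^3$, for large data and all powers up to and including the energy-critical quintic one. The polynomial localization of the data required in earlier works is replaced by the weight $(\log|x|)^a$ with $a>\frac32$. This exponent is optimal: for $a<\frac32$, the spacetime bounds fail and the flow is not uniformly continuous near the origin. The proof rests on scale-invariant Strichartz inequalities and on a resolvent bound of Kenig--Ruiz--Sogge type for the Anderson Hamiltonian.
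\end{abstract}

\section{Introduction}

This work concerns the defocusing equation
\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu=-\Delta u+u\xi+|u|^{m-1}u
\end{equation}
on $\R^3$, where $\xi$ is a real spatial Gaussian white noise. The Anderson Hamiltonian $\CH=-\Delta+\xi$ is the limit of $-\Delta+\rho_\eps*\xi+c_\eps$ for a mollifier $\rho_\eps$ and diverging constants $c_\eps$. It is unbounded from below \cite{HL}, and its lowest eigenvalue in a box of side $R$ is of order $-(\log R)^2$ \cite{HL2}. The energy therefore controls a solution only together with some localization.

\medskip

The equation was first solved on $\mathbb T^2$ by Debussche and Weber \cite{DW}, and then on $\R^2$ for polynomially localized data in \cite{DM,DRTV}. On $\mathbb T^3$, local solutions in the operator domain are constructed in \cite{GUZ}, and Hartree nonlinearities are treated in \cite{DJZ}. The closest work to the present one is that of Mouzard and Zachhuber \cite{MZ}. They construct energy solutions to \eqref{NLS} on $\R^3$ for data in $e^X(H^1\cap L^2_\mu)$, where $X$ is a bounded random field and the weight is $\langle x\rangle^\mu$ with $0<\mu\le1$. Their three-dimensional Strichartz inequalities lose $\frac3{2p}$ derivatives. These give uniqueness for a Hartree nonlinearity, but not for \eqref{NLS} with any $m>1$.

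\medskip

We obtain well-posedness in the whole range $m\le5$ of the deterministic theory, under a logarithmic localization. Let $\ell(x)=\log(2+\langle x\rangle)$. For the bounded field $X$ of Section \ref{sec:exist} and a weight $\omega\gtrsim\ell$, set
\[
\CD^1_\omega=\big\{u\in e^XH^1(\R^3):\ \omega u\in L^2(\R^3)\big\},\qquad\CD^1=\CD^1_\ell .
\]
The weight $\omega=\langle x\rangle^\mu$ gives the space of \cite{MZ}.

\begin{thmA}
Let $\omega=\ell^a$ with $a>\frac32$, or $\omega=\langle x\rangle^\mu$ with $0<\mu\le1$. Almost surely, for every $1\le m\le5$ and $u_0\in\CD^1_\omega$, equation \eqref{NLS} has a unique solution $u\in C(\R,\CD^1_\omega)$ with $u(0)=u_0$. It conserves mass and energy, depends continuously on $u_0$, and satisfies $\|u(t)\|_{\CD^1}\le C(u_0)\log(2+|t|)$. For data in a bounded subset of $\CD^1_{\ell^a}$ and $|t|\le T$,
\begin{equation}\label{mainbounds}
\|u\|_{L^4([-T,T],L^\infty)}\le C,\qquad\|\ell^a(u-u')(t)\|_{L^2}\le C\|\ell^a(u_0-u_0')\|_{L^2}^{1/2}.
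\end{equation}
If $m<5$, uniqueness holds in $L^\infty_{\rm loc}(\R,\CD^1_\omega)$.
\end{thmA}

Both bounds in \eqref{mainbounds} fail for $a<\frac32$, whatever the power and even for small data.

\begin{thmB}
Let $1\le a<\frac32$ and $1<m\le5$. Almost surely, for all $\varrho,T>0$, there are compactly supported data $u_0^n,u_0'^n$ of norm at most $\varrho$ in $\CD^1_{\ell^a}$ whose solutions satisfy
\[
\|u_0^n-u_0'^n\|_{\CD^1_{\ell^a}}\to0,\qquad\inf_n\|\ell^a(u^n-u'^n)(T)\|_{L^2}>0,\qquad\inf_{0\le t\le T}\|u^n(t)\|_{L^\infty}\to\infty .
\]
\end{thmB}

We do not treat the endpoint $a=\frac32$, and Theorem B does not assert non-uniqueness.

\medskip

Let us outline the proof. A wave of frequency $N$ is scattered by the noise after a time $N^{-1}$, so $\CH$ is not a perturbation of $-\Delta$ over unit times. We control its resolvent at distance one from the spectrum by switching on the noise as a Brownian motion, while the spectral parameter follows a characteristic. This method comes from random matrices \cite{SW,YauYin}. We monitor the fourth moment of a row of the resolvent and its two entrywise squares. These quantities were used for the lattice Anderson model by Black, Drogin and Hern\'andez \cite{BDH}, in the preprint \cite{OAI}, and along a Brownian flow by Yang and Yin \cite{YY}. Those works do not cover singular potentials, so we give a complete argument. It yields Strichartz inequalities in $L^p_tL^\infty_x$ without loss for some $p<4$.

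To reach $a>\frac32$, the inequalities must hold at frequency $N$ up to distance $\exp(N^{1-\kappa})$ from the origin, for every $\kappa>0$. Using Maurey's empirical method \cite{Pi}, we show that the resolvent obeys almost the same $L^{4/3}\to L^4$ bound as the free one. Gaussian isoperimetry and Kato smoothing, used as in \cite{RS}, then give the required probability estimate.

The nonlinearity does not preserve $e^XH^1$, since $X$ has less than half a derivative. We therefore measure regularity in time, as in Kato \cite{Ka}. For $m=5$ we count concentration bubbles as in \cite{Bo} and control each of them by the Euclidean theorem \cite{CKSTT}, in the spirit of \cite{IP}. As in Kwak \cite{Kw}, weak limits replace a stability theory.

\medskip

Section \ref{sec:exist} constructs energy solutions. Sections \ref{sec:res} and \ref{sec:str} contain the linear estimates. Theorem A is proved in Section \ref{sec:uniq} and Theorem B in Section \ref{sec:opt}. The appendices contain the renormalization and the construction of $\CH$. We write $\|\cdot\|_q$ for the $L^q$ norm. Frequencies $N,K$ are dyadic. The mollifier $\rho\ge0$ is smooth, even and supported in the unit ball. On $\R^3$, implicit constants may depend on the realization of the noise.

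\section{Existence of energy solutions}\label{sec:exist}

We say that a quadratic form $\fh$ has \emph{size} $\Lambda$ if
\begin{equation}\label{form}
\fh(e^Xv)=\int e^{2X}|\nabla v|^2+\mathsf b\cdot\nabla|v|^2+\mathsf c|v|^2
\end{equation}
with real coefficients such that, for a small $\kappa>0$,
\[
|X|\les1,\qquad|X(x)-X(y)|\les(\Lambda(x)|x-y|)^{\frac12-\kappa},\qquad|\mathsf b|\les\Lambda,\qquad|\mathsf c|\les\Lambda^2 .
\]
For $u=e^Xv$, $u'=e^Xv'$ and a real Lipschitz function $\phi$, such a form satisfies
\begin{equation}\label{comm}
\fh(u,\phi u')-\fh(\phi u,u')=\int e^{2X}\nabla\phi\cdot(\overline{v'}\nabla v-v\nabla\overline{v'}),\qquad\Re\fh(u,\phi^2u)=\fh(\phi u)-\|u\nabla\phi\|_2^2 .
\end{equation}

By Proposition \ref{prop:constr}, the form $\fh$ of $\CH$ has size $\ell$ on $\R^3$. Take $\Lambda=\Lambda_0\ell$ with $\Lambda_0$ large. Then $\CL=\CH+\Lambda^2\ge1$ has compact resolvent and form domain $\CD^1$, with
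\[
\|u\|_{\CD^1}^2:=\langle\CL u,u\rangle\asymp\|\nabla v\|_2^2+\|\ell v\|_2^2\gtrsim\|u\|_6^2 .
\]
We denote the dual space by $\CD^{-1}$.

If $(\CL+N^2)u=f$, then \eqref{comm} gives $\|(N+\Lambda)^2u\|_2\les\|f\|_2$. Local boundedness \cite[Theorem 8.17]{GT}, applied to $v$ on balls of radius $(N+\Lambda(x))^{-1}$, then gives
\begin{equation}\label{ultra}
\|(\CL+N^2)^{-1}\|_{2\to\infty}\les N^{-1/2}.
\end{equation}
The second identity in \eqref{comm} implies the Davies--Gaffney estimate. Together with \eqref{ultra}, it gives Gaussian heat kernel bounds \cite{CS}. Hence \cite[Chapter 7]{Ou}, for $\varphi\in C_c^\infty(\R)$,
\begin{equation}\label{kernel}
|\varphi(\CL/N^2)(x,y)|\les N^3(1+N|x-y|)^{-10}.
\end{equation}

\begin{definition}
An energy solution on an interval $I$ is a function $u\in L^\infty_{\rm loc}(I,\CD^1_\omega)$ satisfying \eqref{NLS} in $\CD^{-1}$. Its energy is $\mathcal E(u)=\frac12\fh(u)+\frac1{m+1}\|u\|_{m+1}^{m+1}$.
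\end{definition}

An energy solution has $\partial_tu\in L^\infty_{\rm loc}\CD^{-1}$, so it is $\frac12$-H\"older in time with values in $L^2$. By \eqref{comm} and a truncation of $\phi$, it conserves mass and satisfies
\begin{equation}\label{flux}
\Big|\frac{\rm d}{{\rm d}t}\|\phi u\|_2\Big|\les\|\nabla\phi\cdot\nabla v\|_2 .
\end{equation}

\begin{proposition}\label{prop:exist}
For $1\le m\le5$ and $u_0\in\CD^1_\omega$, there is a global energy solution with
\[
\mathcal E(u(t))\le\mathcal E(u_0),\qquad\|u(t)\|_{\CD^1}\le C\log(2+|t|),\qquad\|\omega u(t)\|_2\le\|\omega u_0\|_2+C\langle t\rangle^2,
\]
where $C$ depends only on the noise and on a bound for $\|u_0\|_{\CD^1}$.
\end{proposition}

\begin{proof}
We use compactness, as in \cite{MZ}. Replace $\CH$ by $\CL-\min(\Lambda,n)^2$. The Galerkin method in an eigenbasis of $\CL$ gives a solution $u_n\in L^\infty\CD^1$ with the energy inequality, so $\|u_n\|_{\CD^1}\le C+\|\Lambda u_n\|_2$. For $T\ge2$, the function $\phi=(\ell-\log(2+T))_+$ has $|\nabla\phi|\le1/T$. By \eqref{flux},
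\[
\|u_n(t)\|_{\CD^1}\le C\log T+\frac CT\Big|\int_0^t\|u_n\|_{\CD^1}\Big| .
\]
Gronwall's lemma gives the second bound, and \eqref{flux} with $\phi=\omega$ gives the third. A subsequence converges in $C_{\rm loc}(\R,L^2)$ to an energy solution. The energy inequality passes to the limit because $\ell=o(\omega)$ at infinity.
\end{proof}

\section{Resolvent bounds at high energy}\label{sec:res}

Fix large constants $n_0$ and $C_0$. For $N$ large, let $\eps=N^{-n_0}$ and let $\mathbb T$ be the torus of side $L=N^{100}$, with distance $|x-y|$. We write $(f,g)=\int fg$. An event is \emph{overwhelming} if its complement has probability $O(N^{-D})$ for all $D$. We write $F\prec F'$ if, for every $\kappa>0$, the bound $|F|\le N^\kappa F'$ holds overwhelmingly, simultaneously in all parameters.

\subsection{The flow}

Let $(\xi_t)_{0\le t\le1}$ be a cylindrical Brownian motion on $L^2(\mathbb T)$, and set
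\[
V_t=\rho_\eps*\xi_t,\qquad\sC=\rho_\eps*\rho_\eps,\qquad H_t=-\Delta+V_t+tc_\eps .
\]
By Proposition \ref{prop:constr}, $c_\eps=\int\frac{\sC(x)}{4\pi|x|}\dd x+O(\log N)$, and overwhelmingly all $H_t$ have size $N^\kappa$. As in \eqref{ultra}, an operator $H$ of size at most $N$ satisfies
\begin{equation}\label{Bern}
\|\mathbf 1_{H\le\lambda}\|_{2\to\infty}\les\lambda^{3/4}\qquad(\lambda\ge N^2).
\end{equation}
Consider $k\in\mathbb C$ and $t\in[0,1]$ such that
\[
N/C_0\le\Re k\le C_0N,\qquad\tfrac12\le8\pi\Im k\le2,\qquad s:=8\pi\Im k-t\ge(C_0N)^{-1},
\]
and define
\[
z_t=\Big(k-\frac{it}{8\pi}\Big)^2,\qquad G=(H_t-z_t)^{-1},\qquad M=(-\Delta-k^2)^{-1},\qquad W=G-M .
\]
Then $\eta:=\Im z_t=s\Re k/4\pi\asymp Ns\gtrsim1$, and $\int\dd t/s\les\log N$. All kernels are symmetric, and we write $G_x=G(x,\cdot)$. We have $M(x,y)=e^{ik|x-y|}/4\pi|x-y|$, up to errors $O(e^{-cL})$ which we omit.

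It\^o's formula gives
\begin{equation}\label{Ito}
W=\CM+\CR,\qquad\CM(x,y)=-\int_0^t(G_xG_y,{\rm d}V),\qquad\CR(x,y)=\int_0^t(G_x,\sD G_y)\dd t',
\end{equation}
where $\sD=\Sigma-c_\eps+\dot z$ and $\Sigma$ has kernel $\sC(x-y)G(x,y)$. Since $\int\sC(x-y)M(x,y)\dd y=c_\eps-\dot z+O(\log N)$,
\begin{equation}\label{defect}
\sD=(\Sigma-\Sigma1)+\gamma[W]+O(\log N),\qquad\gamma[W](x)=\int\sC(x-y)W(x,y)\dd y ,
\end{equation}
where functions act by multiplication.

To measure $\sD$, set $\varpi(f,r)=\sup_{|y|\le r}\|f(\cdot+y)-f\|_2$ and
\[
\|f\|_*=\|f\|_2+\sup_{\eps\le r\le1}\frac{\varpi(f,r)}{Nr+N^{1/4}r^{1/2}} .
\]
We write $\|\sD\|_*$ for the corresponding norm of the bilinear form $(f,\sD g)$. If $f=\mathbf 1_{H_t\le\lambda}f$ with $\lambda\ge N^2$, then \eqref{form} gives $\varpi(f,r)\prec(r^{1/2}+\min(1,r\lambda^{1/2}))\|f\|_2$ for $r\ge\eps$. Moreover $\|f\|_*\les\eps^{-1/2}\|f\|_2$ for all $f$. Let $B=\min(H_t^{1/4},\eps^{-1/2})H_t^{-1}\mathbf 1_{H_t>4C_0^2N^2}$, which does not depend on $k$. A dyadic spectral decomposition and \eqref{Bern} yield
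\begin{equation}\label{star}
\|Gf\|_*\prec\|Gf\|_2+\|Bf\|_2,\qquad\|B\|_{1\to2}\prec1,\qquad\|B\|_{2\to2}\les N^{-3/2}.
\end{equation}

We use two standard martingale bounds.
\begin{itemize}
\item[(M1)] The martingale $\CN=\int(F,{\rm d}V)$ has bracket $\langle\CN\rangle=\int\|\rho_\eps*F\|_2^2\le\int\|F\|_2^2$. For $n\ge1$, outside an event of probability $O(e^{-cN^\kappa n}\log N)$, we have $|\CN_t|^2\le N^\kappa n(\langle\CN\rangle_t+N^{-D})$ as long as $\langle\CN\rangle_t\le N^C$. This is the exponential inequality, applied at dyadic values of the bracket.
\item[(M2)] Let $\CN=\sum_i\int Z_i\dd\beta_i$ be operator-valued, with independent Brownian motions $\beta_i$. Suppose $\sum_i(Z_i^*Z_i+Z_iZ_i^*)$ has trace at most $N^C$ and norm at most a deterministic $\sigma_t^2\ge N^{-C}$. Then $\|\CN\|^2\prec\int\sigma_t^2\dd t$. This follows from It\^o's formula for a high Schatten norm and Doob's inequality.
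\end{itemize}
By the resolvent identity, the scalar martingales below and their brackets are overwhelmingly H\"older continuous in all parameters, with norm at most $N^C$. Uniformity in the parameters thus follows from a union bound over a grid of cardinality $N^C$.

\subsection{The local law}

Let $\sA$ be the operator with kernel $|G(x,y)|^2$. Set $\delta=\frac1{100}$ and $\Gamma_{xy}=G_xG_y-M_xM_y$.

\begin{proposition}\label{prop:law}
Overwhelmingly, for all $t,k,x,y$,
\begin{equation}\label{boot}
|W(x,y)|\le N^\delta\Big(N+\frac1{|x-y|+\eps}\Big)^{\frac12},\qquad|\Im W(x,y)|+\|\sD\|_*\le N^{\frac12+\delta},\qquad\|W_x\|_4\le N^{\frac15+\delta}.
\end{equation}
Moreover $\|\Gamma_{xy}\|_2\les N^{0.46}$, $\|\sA\|_{2\to2}\les s^{-1}$ and, for all $f$,
\begin{equation}\label{Nash}
\|\sA f\|_2\prec N^{-\delta}s^{-1}\|f\|_2+N^{\frac25+\frac32\delta}\|f\|_1 .
\end{equation}
\end{proposition}

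\begin{proof}
Fix $k$. The bounds \eqref{boot} hold strictly at $t=0$, and the quantities involved are continuous in $t$. We stop the flow when one of the bounds becomes an equality, and improve each of them by a power of $N$.

Before the stopping time, the Ward identity $G^*G=\Im G/\eta$ and \eqref{star} give
\begin{equation}\label{Ward}
s\|G_x\|_2^2=1+O(N^{-\frac12+\delta}),\qquad\|G_x\|_*\prec s^{-1/2},\qquad\|Gf\|_*\prec\eta^{-1}\|f\|_2 .
\end{equation}
Schur's test gives $\|\sA\|\les s^{-1}$. Write $M=M^<+M^>$, where $M^<$ is the part with $|x-y|\le1/N$. Then $\|M_x^>\|_4\les N^{1/4}$ and $\|M_x^<W_y\|_2\les N^\delta\log N$, which proves the bound on $\Gamma_{xy}$.

\smallskip\noindent\textbf{Step 1: scalar martingales.}
We have
\[
\|\rho_\eps*(M_xM_y)\|_2^2\les(|x-y|+\eps)^{-1},\qquad\|\Im(M_xM_y)\|_2^2\les N .
\]
Also $|M_xM_y|\le|M_x|^2+|M_y|^2$, and the average of $|M_x|^2$ over $x$ in a ball of radius $r$ has $L^2$ norm $O(r^{-1/2})$. Hence (M1) gives, for $\eps\le r\les1/N$,
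\begin{equation}\label{mart}
\CM(x,y)\prec\Big(N+\frac1{|x-y|+\eps}\Big)^{\frac12},\qquad\Im\CM(x,y)\prec N^{\frac12},\qquad\rho_r*\gamma[\CM]\prec r^{-\frac12}.
\end{equation}

Let $\|f\|_*,\|g\|_*\le1$. We telescope $\rho_r*\rho_r-\rho_{2r}*\rho_{2r}=(\rho_r+\rho_{2r})*(\rho_r-\rho_{2r})$ over dyadic $r\in[\eps,1/N]$, and use $\gamma[\CM]\prec\eps^{-1/2}$ for the remainder at scale $\eps$. This gives
\[
(\gamma[\CM],fg)\prec N^{1/2}+\sum_rr^{-1/2}(Nr+N^{1/4}r^{1/2})\les N^{1/2}.
\]
By symmetry of $\Sigma$,
\[
|(f,(\Sigma-\Sigma1)g)|\le\iint\sC(x-y)|G(x,y)||f(x)-f(y)||g(x)-g(y)|\les\eps^{-1}\varpi(f,2\eps)\varpi(g,2\eps)\les N^{1/2}.
\]
Thus \eqref{defect} becomes
\begin{equation}\label{defect2}
\|\sD-\gamma[\CR]\|_*\prec N^{1/2}.
\end{equation}

\smallskip\noindent\textbf{Step 2: Riccati equations.}
Let $G^\#$ be $G$ or $\overline G$, and let $P^\#$ have kernel $sG(x,y)G^\#(x,y)$. We claim that
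\begin{equation}\label{Ric}
P^\#_t=P^\#_0+\int_0^t\big((P^\#)^2-P^\#\big)\frac{{\rm d}t'}s+\sE_t,\qquad\|\sE_t\|_{2\to2}\prec N^{-\frac12+2\delta}.
\end{equation}
It\^o's product formula for $G(x,y)G^\#(x,y)$ produces three kinds of terms.

The drift terms are bounded by $2|G(x,y)||(G_x,\sD G_y)|$. By \eqref{Ward} and Schur's test, this kernel has operator norm $\prec\|\sD\|_*\eta^{-1}s^{-1}\les N^{-1/2+\delta}s^{-2}$.

The covariation is $(G_xG_y,\sC*(G_xG_y)^\#)$. It differs from the kernel of $s^{-2}(P^\#)^2$ by at most $\Upsilon(x,y)+\Upsilon(y,x)$, where
\[
\Upsilon(x,y)=\iint\sC(z-z')|G_x(z)-G_x(z')|^2|G_y(z)|^2\dd z\dd z' .
\]
By \eqref{Ward}, $\int\Upsilon\dd y\prec N^{-2}s^{-2}$ and $\int\Upsilon\dd x\les s^{-2}$. Hence $\|\Upsilon\|\prec N^{-1}s^{-2}$.

The martingale terms have kernel $-G^\#(x,y)(G_xG_y,{\rm d}V)$ or its conjugate. The corresponding $Z_i$ have symmetric kernels, $\sum_i\|Z_i\|_{\rm HS}^2\le N^C$, and
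\[
\sum_i\|Z_if\|_2^2\le\iint|G(x,z)|^2\,|(G^\#fG)(x,z)|^2\dd x\dd z .
\]
Let $\|f\|_2=1$, so that $\|fG\|^2_{\rm HS}\les s^{-1}$. The region $|x-z|\ge N^{-1/2}$ contributes $O(N^{1+2\delta}\eta^{-2}s^{-1})$. In the region $|x-z|\sim r\le N^{-1/2}$ we have $|G|\les N^\delta/r$. Cover it by sets $Q\times Q$, where the cubes $Q$ have side $O(r)$ and bounded overlap. By Schur's test,
\[
\|\mathbf 1_QG^\#\|^2=\eta^{-1}\|\mathbf 1_Q(\Im G)\mathbf 1_Q\|\les\eta^{-1}N^\delta r^2\min(1,Nr).
\]
So this region contributes $O(N^{3\delta}\eta^{-1}s^{-1}\min(1,Nr))$. Summing over dyadic $r$ gives $\sum_iZ_i^*Z_i\les N^{-1+4\delta}s^{-3}$. We multiply by $s^2$ and apply (M2), which proves \eqref{Ric}.

\smallskip\noindent\textbf{Step 3: the drift.}
Let $S$ have kernel $sG(x,y)^2$. At $t=0$ its symbol is a bounded multiple of $\int_{-1}^1(2k+|q|u)^{-1}\dd u=O(\log N/N)$. In the time variable $-\log s$, equation \eqref{Ric} reads $(S-\sE)'=-(S-\sE)-\sE+S^2$. A continuity argument gives $\|S\|_{2\to2}\le N^{-1/3}$.

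Let $\tilde S$ have kernel $sG(x,z)(\sC*G_z)(x)$. By \eqref{Ward}, $\|\tilde S\|_{\infty\to\infty}\les1$ and $\|\tilde S-S\|_{1\to1}\le N^{-1}$. Moreover $\|\tilde S\|_{2\to\infty}\le N^C$. Interpolation gives $\|\tilde S\|_{q\to q}\les N^{-2/(3q)}$ and $\|\tilde S\|_{q\to\infty}\les N^{2C/q}$ for $2\le q<\infty$. By \eqref{Ito}, \eqref{Ward} and \eqref{defect2},
\[
\Big\|\gamma[\CR_t]-\int_0^t\tilde S\gamma[\CR]\frac{{\rm d}t'}s\Big\|_\infty\prec N^{1/2}.
\]
The integral can be absorbed in $L^q$, so $\|\gamma[\CR]\|_q\prec L^{3/q}N^{1/2}$. We insert this bound in the integral and take $q$ arbitrarily large, which gives $\gamma[\CR]\prec N^{1/2}$. Hence $\|\sD\|_*\prec N^{1/2}$ and $\CR(x,y)\prec N^{1/2}$. With \eqref{mart}, this improves the first two bounds in \eqref{boot}.

\smallskip\noindent\textbf{Step 4: diffusion.}
Let $P=s\sA+(1-s\sA1)$. Then $P1=1$ and
\[
\langle(1-P)f,f\rangle=\frac s2\iint|G(x,y)|^2|f(x)-f(y)|^2\ge0 .
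\]
By \eqref{Ward}, $P$ satisfies \eqref{Ric} with a new error $\sE$ of the same size, and now $\sE1=0$.

This error is almost local, by the Combes--Thomas argument. Indeed, for $\psi=e^\phi Gf$, take the real and imaginary parts of $\langle f,e^{2\phi}Gf\rangle$ and use \eqref{comm}. This gives
\[
\|\nabla(e^{-X}\psi)\|_2\les N\|\psi\|_2+\|e^\phi f\|_2,\qquad\eta\|\psi\|_2\les\|\nabla\phi\|_\infty\|\nabla(e^{-X}\psi)\|_2+\|e^\phi f\|_2 .
\]
Hence $\|e^\phi Ge^{-\phi}\|\les\eta^{-1}$ if $|\nabla\phi|\le cs$. The resolvent identity with $(1-\Delta)^{-1}$ then shows that $G_x$ has $L^2$ norm $O(N^{-D})$ outside the ball of radius $N^\delta/s$ around $x$.

Tile $\mathbb T$ by cubes of side comparable to $N^\delta/s$. On each cube, replace $f$ in $\sE f$ by $f$ minus its mean over a fixed dilate of the cube. Poincar\'e's inequality gives
\begin{equation}\label{sumzero}
\|\sE_tf\|_2\prec N^{-\frac12+2\delta}\big\|\min(1,N^\delta|\nabla|/s)f\big\|_2+N^{-D}\|f\|_2 .
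\end{equation}

Let $\bar P$ solve \eqref{Ric} without error, with $\bar P_0=P_0$. It is a Fourier multiplier with symbol $p_t$, where
\[
p_0(q)=\frac{2\Im k}{|q|}\arctan\frac{|q|}{2\Im k},\qquad\frac1{p_t}-1=\frac{8\pi\Im k}s\Big(\frac1{p_0}-1\Big)\asymp\frac{\min(|q|^2,|q|)}s .
\]
Let $\Pi$ be the Fourier projection on $|q|\ge q_0$, and set $Y=(P-\bar P-\sE)(1-\bar P)^{-1}\Pi$. In the time variable $-\log s$,
\[
Y'=-(1-P)Y+\big(\sE\bar P-(1-P)\sE\big)(1-\bar P)^{-1}\Pi,\qquad Y_0=0 .
\]
The homogeneous evolution is a contraction, and $1-p_t\asymp\min(1,|q|^2/s)$. So \eqref{sumzero} gives $\|Y\|\prec N^{-1/2+3\delta}(1+q_0^{-1})$, and therefore
\[
\|s\sA\Pi\|\prec N^{-\frac12+3\delta}(1+q_0^{-1})+\frac s{\min(q_0^2,q_0)} .
\]
For $q_0=N^\delta\max(s^{1/2},N^{-2/5})$, the right side is $O(N^{-\delta})$. Finally $\|(1-\Pi)f\|_2\les q_0^{3/2}\|f\|_1\les sN^{2/5+3\delta/2}\|f\|_1$, which proves \eqref{Nash}.

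\smallskip\noindent\textbf{Step 5: fourth moments.}
We have $\|G_xG_y\|_2^2=(\sA|G_x|^2)(y)$. By (M1) and Minkowski's inequality,
\[
\|\CM_x\|_4^2\prec1+\int_0^t\big\|\sA|G_x|^2\big\|_2\dd t' .
\]
Bound $|G_x|^2$ by $2f_0+2f_1$, where $f_0=|M_x|^2\mathbf 1_{B(x,N^{-\delta})}$, $\|f_1\|_2\les N^{2/5+2\delta}$ and $\|f_1\|_1\les s^{-1}$. We apply \eqref{Nash} to $f_1$. For $f_0$, we use $|M_x|^2\in L^{4/3}$ to get $\|\sA f_0\|_2\les1+N^{-\delta}\sup_y\|W_y\|_4^2$. It follows that $\|\CM_x\|_4^2\prec N^{2/5+3\delta/2}$.

For the drift, interpolating $\Im W$ between $L^1\to L^\infty$ and $L^2\to L^2$ gives $\|\Im G\|_{4/3\to4}\les N^{1/4+\delta}$. By the Ward identity and \eqref{star}, $\|Gf\|_*^2\prec\eta^{-1}N^{1/4+\delta}\|f\|_{4/3}^2$. Duality then gives $\|\CR_x\|_4\prec N^{1/8+\delta}$. This improves the last bound in \eqref{boot}.
\end{proof}

\subsection{A uniform Sobolev inequality}

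Kenig, Ruiz and Sogge \cite{KRS} proved that $\|(-\Delta-k^2)^{-1}\|_{4/3\to4}\les|k|^{-1/2}$ on $\R^3$. By exponential decay of the kernel, $M$ satisfies the same bound on $\mathbb T$.

\begin{proposition}\label{prop:KRS}
We have $\|G\|_{4/3\to4}\prec N^{-1/2}$.
\end{proposition}

\begin{proof}
Let $\vartheta=N^{-1/2}+\sup_{t'\le t}\|G_{t'}\|_{4/3\to4}$. By continuity in $t$, it suffices to prove
\begin{equation}\label{theta}
\vartheta^2\prec N^{-1/2}\vartheta+N^{-\delta/2}\vartheta^2
\end{equation}
as long as $\vartheta\le N^{-1/4}$.

We estimate $(f,Gg)$ for nonnegative $f,g$ in the unit ball of $L^{4/3}$. The part of $f$ above height $N^{9/4}$ has $L^1$ norm at most $N^{-3/4}$. It contributes $O(N^{-1/2})$, by the bounds on $M$ and $\|W_x\|_4$. The same holds for $g$. Decomposing the rest into $O(\log N)$ level sets, we may assume that $f\le\alpha^{-3/4}$ has support of measure $O(\alpha)$, and likewise for $g$ with $\alpha'$, where $N^{-3}\le\alpha\le\alpha'$. Splitting $G=M^<+(M^>+W)$ gives
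\[
\|f\|_1\|\sA f\|_\infty+\|g\|_1\|\sA g\|_\infty\les N^{1/2}.
\]

As long as $\alpha Ns^2\ge1$, we have $|(f,Gg)|\les\eta^{-1}\alpha^{-1/2}\les N^{-1/2}$. It remains to bound the increment of $(f,Gg)$ over $O(\log N)$ intervals $I$, on each of which $\alpha Ns^2\le1$ and $s$ varies by a factor at most two. On such an interval, \eqref{Nash} gives
\[
\|f\|_1\|g\|_1(\sA f,\sA g)\prec N^{-\delta}s^{-2}.
\]
Also $\|Gf\|_2^2,\|Gg\|_2^2\les\vartheta/\eta$. By \eqref{star}, the drift contributes $\prec N^{-1/2+\delta}\vartheta$.

Let $\CM_I$ be the increment of $\CM$ over $I$. There are $N^{Cn}$ configurations of $2n$ grid points. So (M1) gives, simultaneously for all $I$, all $n\le N^3$ and all points $x_i,y_j$,
\[
\Big|\frac1{n^2}\sum_{i,j\le n}\CM_I(x_i,y_j)\Big|^2\prec n\int_I\Big\|\frac1{n^2}\sum_{i,j\le n}G_{x_i}G_{y_j}\Big\|_2^2\dd t'+N^{-D}.
\]
With the noise fixed, average this inequality over independent points $x_i$ of density $f/\|f\|_1$ and $y_j$ of density $g/\|g\|_1$. The mean of $|n^{-1}\|f\|_1\sum_iG_{x_i}|^2$ is at most $|Gf|^2+n^{-1}\|f\|_1\sA f$. By Jensen's inequality, up to a negligible error,
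\begin{align*}
|(f,\CM_Ig)|^2&\prec n\int_I\Big(|Gf|^2+\frac{\|f\|_1}n\sA f,\ |Gg|^2+\frac{\|g\|_1}n\sA g\Big)\dd t'\\
&\prec ns\vartheta^4+N^{-1/2}\vartheta+\frac{N^{-\delta}}{ns}.
\end{align*}
Choosing an integer $n\asymp N^{-\delta/2}/(s\vartheta^2)$ proves \eqref{theta}.
\end{proof}

\section{Strichartz inequalities}\label{sec:str}

\subsection{Large tori}

\begin{proposition}\label{prop:torus}
Let $\chi\in C_c^\infty(0,\infty)$ and $0<\kappa<\frac1{20}$. For $N$ large, with probability at least $1-\exp(-N^{1-3\kappa})$, the operator $U(\tau)=e^{-i\tau H_1}\chi(H_1/N^2)$ satisfies
\begin{align}
\|U(\tau)f\|_{L^p([0,1],L^\infty)}&\les N^{\frac32-\frac2p}\|f\|_2&&(3.9\le p\le\infty),\label{T1}\\
\|U(\tau)\delta_y\|_{L^4_xL^2_\tau(TN^{-2}\le|\tau|\le1)}&\les N^{\frac54}\big(T^{-\frac14}+N^{-\frac\kappa2}\big)&&(T\ge1,\ y\in\mathbb T).\label{T2}
\end{align}
\end{proposition}

\begin{proof}
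For $E\in N^2\operatorname{supp}\chi$, take $k=\sqrt{E+i}+i/8\pi$. Then $z_1=E+i$ and $s\asymp1-t+1/N$. For $|\tau|\le1$, set
\[
\CK[G](\tau)=\frac1\pi\int e^{-i\tau E}\chi(E/N^2)\Im G\dd E .
\]
In the variable $\Re k$, the integral $\CK[M]$ is the kernel of $e^{i\tau\Delta}$ with a smooth cutoff at frequency $N$. The usual dispersive bound gives
\begin{equation}\label{disp}
|\CK[M](\tau,x,y)|\les N^3(1+N^2|\tau|+N|x-y|)^{-3/2}.
\end{equation}
The Poisson kernel has the Lipschitz function $e^{-|\tau|}$ as Fourier transform. Hence, at $t=1$,
\begin{equation}\label{Poisson}
\CK[G](\tau)=e^{-|\tau|}U(\tau)+r_\tau(H_1),\qquad|r_\tau(\lambda)|\les\frac{N^2}{N^4+\lambda^2}.
\end{equation}
By \eqref{Bern}, $\|r_\tau(H_1)\|_{1\to\infty}\les N$ and $\|r_\tau(H_1)\|_{1\to4}\les N^{1/4}$.

\smallskip\noindent\textbf{Step 1: \eqref{T1} holds overwhelmingly.}
It suffices to treat $p=3.9$ and $\chi\ge0$. Let $\mathcal Q_t$ be the supremum of
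\[
\int\chi(E/N^2)\big\langle\Im G_t\,\hat F(E),\hat F(E)\big\rangle\dd E,\qquad\hat F(E)=\int_0^1e^{i\tau E}F(\tau)\dd\tau,
\]
over $\|F\|_{L^{p'}L^1}\le1$. This quadratic form has kernel $\pi\CK[G](\tau-\tau')$. We split $G=M+\CM+\CR$. By \eqref{disp} and Young's inequality, $M$ contributes $O(N^{3-4/p})$.

The kernel $\CK[\CM]$ is a martingale with integrand $-\CK[M_xM_y]-\CK[\Gamma_{xy}]$. At a point at distances $r_1,r_2$ from $x,y$, the product $M_xM_y$ is $\frac{r_1+r_2}{4\pi r_1r_2}$ times the free kernel at distance $r_1+r_2$. So \eqref{disp} gives
\[
\|\CK[M_xM_y]\|_2\les N^{5/2}(1+N^2|\tau|)^{-1}.
\]
The function $\Gamma_{xy}$ is analytic in $k$, so Cauchy's estimate gives $\|\partial_E\Gamma_{xy}\|_2\les N^{0.46}/(Ns)$. Integrating by parts,
\[
\|\CK[\Gamma_{xy}]\|_2\les N^{2.46}(1+Ns|\tau|)^{-1}.
\]
By (M1), $\CK[\CM]\prec N^{1.96}|\tau|^{-1/2}$. Since $p<4$ and $1.96<3-4/p$, this term also contributes $O(N^{3-4/p})$.

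The Hausdorff--Young inequality for Hilbert-valued functions gives $\int\chi\|B\hat F\|_2^2\dd E\prec N^{2-4/p}$. By \eqref{star} and the Ward identity, the contribution of $\CR$ is
\[
\prec N^{\frac12+\delta}\int_0^t\Big(\frac{\mathcal Q_{t'}}{Ns}+N^{2-\frac4p}\Big)\dd t' .
\]
The first term can be absorbed, so $\mathcal Q_1\les N^{3-4/p}$. For any Hilbert-valued $g$,
\[
\iint_{[0,1]^2}e^{-|\tau-\tau'|}\langle g(\tau),g(\tau')\rangle\ge\Big\|\int_0^1e^{-\tau}g(\tau)\dd\tau\Big\|^2 .
\]
Taking $g=e^{i\tau H_1}\chi^{1/2}(H_1/N^2)F$ and using \eqref{Poisson}, we obtain the dual of \eqref{T1}.

\smallskip\noindent\textbf{Step 2: improving the probability.}
Let $\chi'\in C_c^\infty(0,\infty)$ equal one near $\operatorname{supp}\chi$. The Gaussian isoperimetric inequality states that the $L^2$-neighbourhood of radius $r$ of a set of probability at least $\frac12$ has probability at least $1-e^{-r^2/2}$. So, with the required probability,
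\[
H_1=H+h,\qquad\|h\|_2\le N^{\frac12-\kappa},
\]
where $H$ satisfies \eqref{Bern} and \eqref{T1} for $\chi'$, and its resolvent $G$ at $E+i$ satisfies \eqref{boot} and $\|G\|_{4/3\to4}\le N^{-1/2+\kappa/2}$ for $E\in N^2\operatorname{supp}\chi'$. By Proposition \ref{prop:constr}, we may also assume \eqref{Bern} for $H_1$.

Let $G^h$ be the resolvent of $H_1$. A Neumann series gives $\|G^h\|_{4/3\to4}\les N^{-1/2+\kappa/2}$ and
\[
\|G_x^h-G_x\|_4\les\|GhG_x\|_4\les N^{\frac14-\frac\kappa2}.
\]
For the last bound we split $G_x=M_x^<+(M_x^>+W_x)$ and use
\[
\|GhM_x^<\|_4\les\big(\|M_x^<\|_{8/3}^2+N^{1/4}\|M_x^<\|_2\big)\|h\|_2\les N^{-1/4}\|h\|_2 .
\]
By Plancherel's theorem and Minkowski's inequality, $\|\CK[G^h-M]\delta_y\|_{L^4_xL^2_\tau}\les N^{5/4-\kappa/2}$. Together with \eqref{disp} and \eqref{Poisson}, this proves \eqref{T2}.

For \eqref{T1}, let $\psi=U(\tau)f$ with $\|f\|_2=1$, so that $(i\partial_\tau-H)\psi=h\psi$. The resolvent bounds show that the spectral projections of $H$ and $H_1$ on the relevant unit intervals have $L^2\to L^4$ norm $O(N^{-1/4+\kappa/4})$. By orthogonality in time, the operators $|h|^{1/2}U(\tau)$ and $|h|^{1/2}e^{-i\tau H}\chi'(H/N^2)$ are bounded from $L^2$ to $L^2([0,1]\times\mathbb T)$, uniformly in $N$. Duhamel's formula and the Christ--Kiselev lemma \cite{CK} give $\|\chi'(H/N^2)\psi\|_{L^pL^\infty}\les N^{3/2-2/p}$ on every unit interval.

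The time frequencies of $\psi$ lie in $N^2\operatorname{supp}\chi$. So $(1-\chi'(H/N^2))\psi$ is obtained from $h\psi$ by the multiplier $(E-H)^{-1}(1-\chi'(H/N^2))$, cut off smoothly in $E$ near this set. By \eqref{Bern}, its time kernel has $L^2\to L^\infty$ norm $O(N^{3/2}(1+N^2|\tau|)^{-2})$. Thus $S=\sup_{|I|=1}\|\psi\|_{L^p(I,L^\infty)}<\infty$ satisfies
\[
S\les N^{\frac32-\frac2p}+N^{-1/2}\|h\|_2S,
\]
which gives \eqref{T1}.
\end{proof}

\subsection{Full space}

From now on, fix $0<\nu\le\frac1{100}$ such that $\omega\gtrsim\ell^{3/2+\nu}$, and define $p\in(3.9,4)$ by $\frac2p-\frac12=\frac\nu6$. By \eqref{kernel},
\begin{equation}\label{far}
|\varphi(\CL/N^2)g(x)|\les N^{3/2}\ell(x)^{-\frac32-\nu}\|\omega g\|_2 .
\end{equation}
The right side is $O(N^{-\nu/3}\|\omega g\|_2)$ outside $\Omega_N=\{\ell\le N^{1-\nu/3}\}$.

Consider the cubes of side $L$ centred at the points $y_j\in\frac L{100}\mathbb Z^3$ within distance $L$ of $\Omega_N$. Periodizing $\xi$ on the $j$-th cube gives a copy $H^j$ of $H_1$. Fix $\chi_0,\chi\in C_c^\infty(0,6)$ with $\chi_0=1$ on $[\frac14,2]$ and $\chi=1$ near $\operatorname{supp}\chi_0$, and let $U_j(\tau)=e^{-i\tau H^j}\chi(H^j/N^2)$. There are at most $\exp(CN^{1-\nu/3})$ cubes. Take $\kappa=\nu/10$. By the Borel--Cantelli lemma, almost surely for $N$ large, all $H^j$ satisfy Proposition \ref{prop:constr}(iii) and Proposition \ref{prop:torus} for the finitely many cutoffs used below.

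Let $\zeta_j$ be a cutoff equal to one on $B(y_j,L/8)$, supported in $B(y_j,L/4)$, with $|\nabla\zeta_j|\les1/L$. Let $X',X''$ be the fields of $\CH$ and $H^j$ in Proposition \ref{prop:constr}(iii), and set
\[
\sJ_j=\zeta_je^{X'-X''}=\zeta_j(1+O(N^{-100})),\qquad\Pi_j=\mathbf 1_{H^j\le N^{20}}.
\]
Suppose that $(i\partial_t-\CH)w=F$. Test this equation against $\sJ_j\Pi_j\psi$, move $\zeta_j$ to the other argument with \eqref{comm}, and replace the coefficients of $\CH$ by those of $H^j$. Each error carries a factor $N^{-100}$. We obtain
\begin{equation}\label{transfer}
(i\partial_t-H^j)\Pi_j\sJ_jw=\Pi_j\sJ_jF+r_j,\qquad\sum_j\|r_j\|_2^2\les N^{-20}\|w\|_{\CD^1}^2 .
\end{equation}
Comparing $\sJ_jw$ with $\zeta_je^{X''-X'}w$, which lies in the form domain of $H^j$, we also get $\|(1-\Pi_j)\sJ_jw\|_2\les N^{-9}\|w\|_{\CD^1}$.

\begin{lemma}\label{lem:compare}
Let $\varphi$ be smooth and supported in $[\frac14,2]$. Let $x\in\Omega_N$, and let $y_j$ be a nearest centre. For $|\tau|\le1$,
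\[
|\varphi(\CL/N^2)e^{-i\tau\CL}g(x)|\les\|U_j(\tau)\sJ_jg\|_\infty+(1+N^2|\tau|)N^{-1/4}\|g\|_2 .
\]
\end{lemma}

\begin{proof}
The left side is $|\langle g,w(-\tau)\rangle|$, where $w(t)=e^{-it\CL}w_0$ and $w_0=\bar\varphi(\CL/N^2)\delta_x$. By \eqref{kernel} and \eqref{flux}, $\|w_0\|_1\les1$ and $\||\cdot-x|w(-\tau)\|_2\les N^{5/2}$. So we may insert $\sJ_j$ in both arguments, at a cost $O(N^{-1}\|g\|_2)$.

We have $(i\partial_t-\CH)w=\Lambda^2w$, and $\Lambda^2=\Lambda(x)^2+O(\log^2N)$ on the cube. Hence \eqref{transfer} gives, for all $t$,
\[
\big\|\sJ_jw(t)-e^{-it(H^j+\Lambda(x)^2)}\sJ_jw_0\big\|_2\les|t|N^{3/2}\log^2N+N^{-1}.
\]
Since $\chi_0(\CL/N^2)w_0=w_0$, Fourier inversion shows that $\chi_0((H^j+\Lambda(x)^2)/N^2)$ fixes $\sJ_jw_0$ up to $O(N^{-1/4})$ in $L^2$. As $\Lambda(x)=o(N)$, the same holds for $\chi(H^j/N^2)$. The lemma follows.
\end{proof}

\begin{theorem}\label{thm:Str}
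Let $\varphi$ be as above and $|I|\le1$. If $w\in L^\infty(I,\CD^1_\omega)$ solves $(i\partial_t-\CH)w=F_1+F_2$, then
\[
N^{\frac2p-\frac32}\|\varphi(\CL/N^2)w\|_{L^pL^\infty}\les\|w\|_{L^\infty L^2}+\|F_1\|_{L^1L^2}+N\|F_2\|_{L^{4/3}L^1}+N^{-1-\frac\nu6}\|w\|_{L^\infty\CD^1_\omega}.
\]
\end{theorem}

\begin{proof}
Bounded $N$ and points outside $\Omega_N$ are covered by \eqref{far}. On $\Omega_N$, Lemma \ref{lem:compare} reduces the claim to bounding the $\ell^2_j$ norm of $\|\chi(H^j/N^2)\sJ_jw\|_{L^pL^\infty}$. Apply \eqref{T1} to Duhamel's formula for \eqref{transfer}. For $F_2$, use also the dual of \eqref{T1} with exponent $4$ and the Christ--Kiselev lemma. We sum over $j$ by Minkowski's inequality and the bounded overlap of the cubes.
\end{proof}

\section{Uniqueness of energy solutions and global well-posedness}\label{sec:uniq}

Let $P_{\le N}=\varphi_0(\CL/N^2)$, where $\varphi_0$ is smooth, equal to one on $[0,1]$ and supported in $[-1,2]$. Set $P_1=P_{\le1}$ and $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$. We write $u_N$, $u_{\le N}$ and $u_{>N}$ accordingly.

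In this section $u$ is an energy solution with $\|u(t)\|_{\CD^1_\omega}\le R$, and $F=|u|^{m-1}u$. Implicit constants depend on $R$ but not on $m$. We have
\begin{equation}\label{basic}
\sum_N\big(N^2\|u_N\|_2^2+N^{-2}\|\partial_tu_N\|_2^2\big)\les1,\qquad\|u_{\le N}\|_\infty\les N^{1/2}.
\end{equation}
For an interval $J$, set
\[
d_N(J)=N^{\frac2p-\frac12}\|u_N\|_{L^p(J,L^\infty)},\qquad\alpha_N(J)=N^{-\frac12}\|u_N\|_{L^\infty(J\times\R^3)}\les1 .
\]
At each time, bound the low frequencies by $\alpha_NN^{1/2}$ and the high ones by H\"older's inequality, and optimize the threshold. This gives
\begin{equation}\label{Hedberg}
\Big\|\sum_{N_0<N\le K}\|u_N\|_\infty\Big\|_{L^4(J)}^4\les\sup_{N>N_0}\alpha_N^{4-p}\sum_{N\le K}d_N^p .
\end{equation}

\subsection{Spacetime bounds}

In this subsection we only use that the nonlinearity $f$ satisfies $f(0)=0$ and $|f(z)-f(z')|\les(1+|z|+|z'|)^{m-1}|z-z'|$. We may therefore assume $4\le m\le5$. Since $\|u_N\|_m^m\les N^{-2}\|u_N\|_\infty^{m-2}$,
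\begin{equation}\label{high}
\big\||u_{>K}|^m\big\|_{L^{4/3}(J,L^1)}\les|J|^{\frac{5-m}4}\Big(\sum_{N>K}\big(N^{-2}\|u_N\|_{L^4(J,L^\infty)}^{m-2}\big)^{\frac1m}\Big)^m .
\end{equation}

\begin{lemma}\label{lem:apriori}
Let $|J|\le1$ and $b(t)=1+\|u_{\le K}(t)\|_\infty$. If
\begin{equation}\label{hyp}
\int_Jb^{m-1}+\big(1+\|b\|_{L^4(J)}\big)K^2\big\||u_{>K}|^m\big\|_{L^{4/3}(J,L^1)}\le C_1,
\end{equation}
then $\sum_{N\le K}d_N(J)^p\le C(R,C_1)$.
\end{lemma}

\begin{proof}
Since $d_N^p\les N^2|J|$, we only need to consider $N\le K$ with $N^2|J|\ge2$. Let $h=N^{-2}$, $J'=J\cap(J-h)$ and $w=u(\cdot+h)-u$. We estimate $d_N(J')$. The same argument with $-h$ covers the rest of $J$.

Let $b'=b+b(\cdot+h)$. According to whether $|u|+|u(\cdot+h)|\le4b'$ or not, we split $(i\partial_t-\CH)w=F_1+F_2$, with
\[
|F_1|\les b'^{\,m-1}|w|,\qquad|F_2|\les|u_{>K}|^m+|u_{>K}(\cdot+h)|^m .
\]
The function $\Lambda^2$ is Lipschitz, so $[\Lambda^2,P_{\le K}^2]$ is bounded on $L^2$ by \eqref{kernel}. Therefore
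\[
\Big|\frac{\rm d}{{\rm d}t}\|w_{\le K}\|_2^2\Big|\les b'^{\,m-1}\|w\|_2^2+b'\|F_2\|_1,\qquad\|w_{>K}\|_2\les K^{-1}.
\]
Apply Gronwall's lemma from an arbitrary time in $J'$, and average over that time. This gives
\[
N\|w\|_{L^\infty(J',L^2)}\les c_N+\frac NK,\qquad c_N=N|J|^{-1/2}\|w\|_{L^2(J',L^2)} .
\]
Here $\sum_Nc_N^2\les1$. This follows from \eqref{basic} and Schur's test, since $\|w_{N'}\|_{L^2L^2}$ is bounded both by $2\|u_{N'}\|_{L^2L^2}$ and by $h\|\partial_tu_{N'}\|_{L^2L^2}$.

Let $\tilde P_N=P_N(e^{-ih\CL}-1)^{-1}$. It is a smooth function of $\CL/N^2$ supported in $[\frac14,2]$. Duhamel's formula on $[t,t+h]$ gives
\[
u_N(t)=\tilde P_Nw(t)+i\int_0^h\tilde P_Ne^{-i(h-t')\CL}(F-\Lambda^2u)(t+t')\dd t' .
\]
By Theorem \ref{thm:Str}, the first term contributes $O(c_N+N/K+N^{-\nu/6})$ to $d_N(J')$. In the integral we use \eqref{kernel} and treat three parts.
\begin{itemize}
\item We have $\|\Lambda^{1/2-\nu}P_N\|_{2\to2}\les N^{1/2-\nu}$. So $\Lambda^2u$ contributes $O(N^{\nu/6-\nu})$.
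\item By Young's inequality in time, $F\mathbf 1_{|u|>2b}$ contributes $O(N^2\||u_{>K}|^m\|_{L^{4/3}L^1})=O(N^2/K^2)$.
\item The function $g=\mathbf 1_J\|F\mathbf 1_{|u|\le2b}\|_2$ satisfies $g^2\les b^{2m-6}\le b^{m-1}$, so $\|g\|_2\les1$. This part contributes $h^{1/2-1/p}\|g_h\|_p$, where $g_h(t)$ is the mean of $g$ on $[t,t+h]$. If $g^*$ is the maximal function of $g$, then $g_h\le\min(g^*,h^{-1/2}\|g\|_2)$. Hence $\sum_Nh^{p/2-1}g_h^p\les\|g\|_2^{p-2}(g^*)^2$, whose integral is $O(1)$.
\end{itemize}
All contributions are bounded in $\ell^p_N$.
\end{proof}

\begin{proposition}\label{prop:L4}
If $m<5$, every energy solution belongs to $L^4_{\rm loc}L^\infty$, with a bound on unit intervals depending only on $R$ and $m$. If $m=5$, every energy solution that is continuous in $\CD^1$ belongs to $L^4_{\rm loc}L^\infty$.
\end{proposition}

\begin{proof}
We work in a compact time interval. For $\lambda\ge1$, set
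\[
\Theta(\lambda)=\sup_{|J|\le\tau_0}\ \sum_{N^2|J|\le\lambda}d_N(J)^p .
\]
Let $C_2$ exceed both $\Theta(1)\les1$ and the constant of Lemma \ref{lem:apriori} for $C_1=1$. Halving intervals gives $\Theta(2\lambda)\le2\Theta(\lambda)$. We show that $\Theta(\lambda)\le2C_2$ implies $\Theta(\lambda)\le C_2$, for $\tau_0$ small and independent of $\lambda$.

Given $J$, let $K\gtrsim\tau_0^{-1/2}$ be the largest frequency with $K^2|J|\le\lambda$. For $N>K$, subdividing $J$ gives
\[
\|u_N\|_{L^4(J,L^\infty)}^4\le\alpha_N^{4-p}d_N^p\les\alpha_N^{4-p}(N/K)^2 .
\]
By \eqref{Hedberg} and \eqref{high}, for every $N_0$,
\[
\|b\|_{L^4(J)}^4\les N_0^2\tau_0+\sup_{N>N_0}\alpha_N^{4-p},\qquad K^2\big\||u_{>K}|^m\big\|_{L^{4/3}L^1}\les\tau_0^{\frac{5-m}4}\sup_{N>K}\alpha_N^{\frac{(4-p)(m-2)}4}.
\]
If $m<5$, then \eqref{hyp} holds with $C_1=1$ for $\tau_0$ small, by H\"older's inequality. If $m=5$, the range of $u$ is compact in $\CD^1$, so $\alpha_N\to0$ uniformly in $J$. We then choose $N_0$ large and $\tau_0$ small.

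In both cases Lemma \ref{lem:apriori} gives the implication. So $\Theta(\lambda)\le C_2$ for all $\lambda$, and \eqref{Hedberg} concludes the proof.
\end{proof}

\subsection{Quintic nonlinearity}

We construct quintic solutions as limits when $m\uparrow5$. We use the theorem of \cite{CKSTT}: any solution in $C\dot H^1\cap L^{10}_{t,x}$ of
\begin{equation}\label{flat}
i\partial_tV=-\Delta V+\lambda|V|^4V
\end{equation}
on $\R^3$ with $\lambda=1$ extends globally and scatters, and its $L^{10}_{t,x}$ norm is bounded in terms of $\|V(0)\|_{\dot H^1}$. Apply this to $\lambda^{1/4}V$ and use the linear Strichartz inequalities. All $\dot H^1$ Strichartz norms of $V$ are then bounded uniformly in $\lambda\in[0,1]$.

\begin{proposition}\label{prop:crit}
For every $R$ there is $\tau_0>0$ such that $\|u\|_{L^4(I,L^\infty)}\le C(R)$ whenever $5-\tau_0\le m<5$, $|I|\le\tau_0$ and $\|u\|_{L^\infty(I,\CD^1_\omega)}\le R$.
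\end{proposition}

\begin{proof}
Consider solutions $u=u^n$ on $[0,T_n]$, with $m_n\uparrow5$, $T_n\to0$ and $\|u\|_{L^4L^\infty}^4=Z$ for a fixed integer $Z$. These norms are finite by Proposition \ref{prop:L4}, and intervals can be shortened. So it suffices to prove $Z\le C(R)$. We pass to subsequences freely. The constants $c,C>0$ depend only on $R$.

Let $\tilde u$ be the linear solution with the same initial data. By Propositions \ref{prop:exist} and \ref{prop:L4} for $m=1$,
\begin{equation}\label{lin10}
\|\tilde u\|_{L^{10}_{t,x}}^{10}\le\|\tilde u\|_{L^4L^\infty}^4\|\tilde u\|_{L^\infty L^6}^6\le C .
\end{equation}

\smallskip\noindent\textbf{Step 1: concentration.}
Divide $[0,T_n]$ into $Z$ intervals $J$ with $\|u\|_{L^4(J,L^\infty)}=1$. By \eqref{high}, Lemma \ref{lem:apriori} applies on each $J$ for all $K$. The frequencies below $c|J|^{-1/2}$ contribute at most $\frac12$ to the norm. So \eqref{Hedberg} provides a \emph{frame} $(N,t_n,x_n)$ with $t_n\in J$ and
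\[
N^2|J|\ge c,\qquad|u_N(t_n,x_n)|\ge cN^{1/2}.
\]
Thus $N\to\infty$, and $\ell(x_n)\les N^{2/3}$ by \eqref{far}. From \eqref{kernel} and $\|\partial_tu_N\|_\infty\les N^{5/2}$, we get
\begin{equation}\label{bubble}
\|u(t)\|_{L^2(B(x_n,C/N))}\ge c/N\qquad\text{for }t\in J,\ |t-t_n|\le cN^{-2}.
\end{equation}
Two frames are called equivalent if $N/N'+N'/N+N^2|t_n-t_n'|+N|x_n-x_n'|$ stays bounded. Otherwise we may assume that this quantity tends to infinity.

\smallskip\noindent\textbf{Step 2: Euclidean limits.}
Choose one frame in each class, and rescale $u$ to $N^{-1/2}u(t_n+t/N^2,x_n+y/N)$. The rescaled time intervals converge to an interval $I_\infty$.

Since $\ell(x_n)=o(N)$, the rescaled coefficients in \eqref{form} converge locally uniformly to those of $-\Delta$, after subtracting a constant from $X$. The rescaled forms of $\CL$ are uniformly coercive, so $\CL$ rescales to operators converging to $-\Delta$ in the strong resolvent sense. By local compactness, the rescaled solutions converge in $C_{\rm loc}L^q_{\rm loc}$ for $q<6$. The limit $V\in L^\infty\dot H^1\cap L^4L^\infty$ solves \eqref{flat} with $\lambda=\lim N^{(m_n-5)/2}\in[0,1]$. Likewise, $\tilde u$ converges to a free wave $\tilde V$.

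We have $|V|^4V\in L^1\dot H^1$, hence $V\in C\dot H^1\cap L^{10}_{t,x}$ and $\|V\|_{L^{10}}\le C$. By \eqref{bubble}, each frame in the class contributes at least $c$ to $\|V\|^{10}_{L^{10}(I_\infty\times\R^3)}$, on disjoint time intervals. So this norm is at least $c$, and each class contains at most $C$ frames.

\smallskip\noindent\textbf{Step 3: the incoming wave of $V$ is $\tilde V$.}
If $\inf I_\infty$ is finite, then $V=\tilde V$ at that time. Suppose that $\inf I_\infty=-\infty$. In this step, implicit constants may depend on $Z$.

Fix $T\ge1$, and set $h=N^{-2}$, $t_1=t_n-Th$ and $\epsilon=T^{-1/4}+N^{-\kappa/2}$. For any $j$ and $y$, let
\[
\psi(t)=N^{-3/2}\sJ_je^{i(t_n-t)H^j}\tilde\chi(H^j/N^2)\delta_y,\qquad\tilde\chi(\lambda)=\frac{\chi(\lambda)}{e^{i\lambda}-1}.
\]
On $[-h,t_1]$, Proposition \ref{prop:torus} gives $\|\psi\|_{L^4_tL^\infty_x}\les N$ and $\|\psi\|_{L^4_xL^2_t}\les\epsilon N^{-1/4}$. By \eqref{basic},
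\[
\|u_K\|_{L^8_tL^4_x}^8\les K^{-4},\qquad\|u_K\|_{L^8_xL^\infty_t}^8\les K+\int\|u_K\|_\infty^6\|u_K\|_2\|\partial_tu_K\|_2\dd t\les K .
\]
Splitting $u$ at a frequency $K\asymp N\epsilon^{-4/5}$, we obtain
\begin{equation}\label{ext}
\big\||u|^2\psi\big\|_{L^2_{t,x}}\les\epsilon(K/N)^{1/4}+N/K\les\epsilon^{4/5}.
\end{equation}
The same bound holds for $u(\cdot+h)$.

By \eqref{transfer},
\[
U_j(Th)\sJ_j(u-\tilde u)(t_1,y)=-iN^{3/2}\int_0^{t_1}\big\langle F(t),\psi(t-h)-\psi(t)\big\rangle\dd t+O(N^{-1}).
\]
We move the difference onto $F$. Since $\|u(t+h)-u(t)\|_2\les N^{-1}$ and $|u|^{m-3}$ is bounded in $L^2L^\infty$, the resulting integral is $O(N^{-1}\epsilon^{4/5})$ by \eqref{ext}. The two boundary terms are integrals over intervals of length $h$. They obey the same bound, because $|u|^{m-2}$ is bounded in $L^\infty L^2$. Lemma \ref{lem:compare} now gives
\[
\limsup_nN^{-1/2}\big\|P_Ne^{-iTh\CL}(u-\tilde u)(t_1)\big\|_{L^\infty(\Omega_N)}\les T^{-1/5}.
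\]
The same argument applies with $P_N$ replaced by $P_{2^lN}$, for each fixed $l\in\mathbb Z$, with a constant depending on $l$.

We rescale and test against a function in $C_c^\infty$. Its images under the rescaled multipliers converge in $L^2$ and are bounded in $L^1$, so they converge in $L^{6/5}$. Hence every Littlewood--Paley piece of $e^{iT\Delta}(V-\tilde V)(-T)$ tends to zero in $L^\infty$ as $T\to\infty$. Since $V$ scatters backward in time, its asymptotic free wave is $\tilde V$.

\smallskip\noindent\textbf{Step 4: counting.}
By Step 3 and the Euclidean Strichartz inequalities, $\|V\|_{L^{10}}\le\|\tilde V\|_{L^{10}}+C\|V\|_{L^{10}}^4$ on each initial segment of $I_\infty$. Since $\|V\|_{L^{10}}\ge c$ on $I_\infty$, a continuity argument gives $\|\tilde V\|_{L^{10}(I_\infty\times\R^3)}\ge c$ for a smaller $c$.

For each class, choose a compact set carrying half of $\iint|\tilde V|^{10}$, and map it back to the original variables. For two different classes, either the images are eventually disjoint, or one has vanishing relative measure in the other. We remove the smaller sets from the larger ones and apply Fatou's lemma. By \eqref{lin10}, there are at most $C$ classes. With Step 2, this gives $Z\le C(R)$.
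\end{proof}

\subsection{Proof of Theorem A}

For $m<5$, Propositions \ref{prop:exist} and \ref{prop:L4} give a global solution satisfying the energy inequality and the first bound in \eqref{mainbounds}. As $m\uparrow5$ with fixed data, these solutions are bounded in $L^\infty_{\rm loc}\CD^1_\omega\cap L^4_{\rm loc}L^\infty$ by Proposition \ref{prop:crit}. A subsequence converges in $C_{\rm loc}L^2$ to a quintic solution with the same properties.

For two energy solutions in $L^4_{\rm loc}L^\infty$,
\[
\Big|\frac{\rm d}{{\rm d}t}\|u-u'\|_2^2\Big|\les\big(\|u\|_\infty+\|u'\|_\infty\big)^{m-1}\|u-u'\|_2^2 .
\]
Gronwall's lemma gives Lipschitz dependence in $L^2$. With Proposition \ref{prop:L4}, this proves both uniqueness statements. If we insert the weight $\ell^{2a}$, which is Lipschitz, then \eqref{comm} adds a term $O(\|u-u'\|_2)$. This proves the second bound in \eqref{mainbounds}. Uniqueness and time reversal turn the energy inequality into an equality.

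Finally, let $u_0^n\to u_0$ in $\CD^1_\omega$ and $t_n\to t$. Then $u^n(t_n)$ converges to $u(t)$ in $L^2$ and is bounded in $\CD^1_\omega$, so $\|\Lambda u^n(t_n)\|_2$ converges. The energies converge as well. Both $\|\cdot\|_{\CD^1}$ and $\|\cdot\|_{m+1}$ are lower semicontinuous, so $u^n(t_n)\to u(t)$ in $\CD^1$. In particular, the gradients $\nabla v^n$ have uniformly small tails on bounded time intervals. By \eqref{flux} with $\phi=(\omega-r)_+$ and $r\to\infty$, so do the functions $\omega u^n$. Hence $u^n(t_n)\to u(t)$ in $\CD^1_\omega$, which proves continuity in time and in the data. \qed

\section{Optimality of the localization}\label{sec:opt}

We prove Theorem B by placing the data in a deep well of the potential. Fix a real $\mathcal U\in C_c^\infty(\R^3)$ such that $-\Delta+\mathcal U$ has lowest eigenvalue $-1$, with normalized ground state $\phi$. Fix a large integer $A$, and define $A'>A$ by
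\[
(A'^{\,m-1}-A^{m-1})\|\phi\|_{m+1}^{m+1}T=\pi .
\]
Then $A'/A\to1$ as $A\to\infty$. We may assume that $\varrho$ is rational. For dyadic $r\to0$, define $\ell_r$ by $Ar^{3/2}\ell_r^a=\varrho$. Since $1\le a<\frac32$, we have $r^{-1-c}\les\ell_r\les r^{-3/2}$ for some $c>0$.

Given $x_r$, use the variable $y=(x-x_r)/r$, and let $\fh_r$ be the form of $r^2\CH$ on $L^2({\rm d}y)$. Consider the event that, on $|y|\le r^{-10}$, the form $\fh_r-\mathcal U$ has coefficients with $|X|+|\mathsf b|+|\mathsf c|\le r^{1/4}$. For $\mathcal U=0$, this holds on a local event of probability tending to one, by \eqref{scale}. The potential $\mathcal U$ corresponds to shifting $\xi$ by $h=r^{-2}\mathcal U((\cdot-x_r)/r)$, with $\|h\|_2^2=C/r$. By the Cameron--Martin theorem, the shifted event has probability at least $\frac14e^{-C/r}$.

The region $\{\ell\asymp\ell_r\}$ contains more than $e^{\ell_r}$ centres for which these events are independent. By the Borel--Cantelli lemma, for all small $r$, one of them occurs, at some point $x_r$.

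Choose $\zeta_1^2+\zeta_2^2=1$, with $\zeta_1$ a cutoff to $|y|\le r^{-10}$ and $|\nabla_y\zeta_i|\les r^{10}$. Let
\[
u_0=Ae^X\zeta_1\phi,\qquad u_0'=A'e^X\zeta_1\phi .
\]
Their norms in $\CD^1_{\ell^a}$ are $O(\varrho)$, and their distance is $O(\varrho(A'/A-1))$. By Proposition \ref{prop:exist} and \eqref{flux}, $\||x-x_r|u(t)\|_{L^2({\rm d}x)}\les1$ on $[0,T]$.

From now on, norms are taken in the variable $y$. The last bound reads $\||y|u\|_2\les r^{-5/2}$, so $r\|\Lambda\zeta_2u\|_2\to0$. Conservation of energy gives $\fh_r(u(t))\le\fh_r(u_0)+O(r^2)=-A^2+o(1)$. By \eqref{comm} and the coercivity of $\CL$,
\[
\fh_r(\zeta_1u)+c\|\zeta_2u\|_6^2\le-A^2+o(1),\qquad\|\zeta_1u\|_2^2+\|\zeta_2u\|_2^2=A^2+o(1).
\]
The ground state is simple and isolated. Therefore, uniformly on $[0,T]$,
\[
u(t)=Ae^{i\theta(t)}\phi+o(1)\quad\text{in }L^2\cap L^6
\]
for some real $\theta(t)$, and similarly for $u'$. In particular $\|u(t)\|_\infty\gtrsim A$. Moreover,
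\[
\frac{\rm d}{{\rm d}t}\langle u,u'\rangle=-i\int\big(|u|^{m-1}-|u'|^{m-1}\big)u\overline{u'}=\frac{i\pi}T\langle u,u'\rangle+o(1).
\]
So $\langle u,u'\rangle(T)=-AA'+o(1)$. In the original variable, this gives $\|\ell^a(u-u')(T)\|_2\gtrsim\varrho$, with a constant independent of $A$. Replacing $\varrho$ by a small multiple, and letting $A\to\infty$ with $r=r(A)$ small, proves Theorem B. \qed

\appendix

\section{Stochastic bounds and renormalization}

The convergence below is known, see \cite{GUZ}. We include a proof because we need a rate. Let $K$ be radial, smooth away from the origin, supported in the unit ball, and equal to $1/4\pi|x|$ near the origin. Write $\sP$ for the paraproduct and $\mathsf\Pi$ for the resonant product. For $\zeta=\rho_\eps*\xi$, set
\[
X_1=-K*\zeta,\qquad X_2=K*\tau_2,\qquad X_3=2K*\tau_3,
\]
\[
\tau_2=|\nabla X_1|^2-c_\eps^1,\qquad\tau_3=\nabla X_1\cdot\nabla X_2,\qquad\tau_4=|\nabla X_2|^2+2\mathsf\Pi(\nabla X_1,\nabla X_3)-c_\eps^2 ,
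\]
where the constants make $\tau_2$ and $\tau_4$ centred. For a coupling $\lambda\in[0,1]$, let
\[
X_\eps=\lambda X_1+\lambda^2X_2+\lambda^3X_3,\qquad Z_\eps=e^{2X_\eps}\big(\lambda\zeta+\lambda^2c_\eps^1+\lambda^4c_\eps^2-\Delta X_\eps-|\nabla X_\eps|^2\big).
\]
The operator $-\Delta+\lambda\zeta+\lambda^2c_\eps^1+\lambda^4c_\eps^2$ then has the form \eqref{form}, with $\mathsf b=\nabla K*Z_\eps$ and $\mathsf c=(\delta_0+\Delta K)*Z_\eps$. These coefficients depend on the noise only within a bounded distance.

\begin{lemma}\label{lem:stoch}
For small $\kappa>0$, there are $\theta>0$ and random variables $\Xi_\eps$ with uniformly Gaussian tails such that the following holds. If $\lambda\Xi_\eps\le1$, then in $C^{1/2-\kappa}\times C^{-3/4}$ on the ball $B(0,10)$,
\[
\|(X_\eps,Z_\eps)\|+\|(X_0,Z_0)\|\le\lambda\Xi_\eps,\qquad\|(X_\eps-X_0,Z_\eps-Z_0)\|\le\eps^\theta,
\]
where $(X_0,Z_0)$ is the limit as $\eps\to0$. For two choices of $K$, the difference of the fields $X_\eps$ obeys the same bounds in $C^1$, and the differences of the constants $c_\eps^i$ converge at rate $\eps^\theta$.
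\end{lemma}

\begin{proof}
By locality, we work on a fixed torus. Allow more generally $\zeta=\mathsf m*\xi$, where $\hat{\mathsf m}$ is real, even and rapidly decreasing, with $|\hat{\mathsf m}(q)|\les\langle q\rangle^\theta$. Write $\alpha-$ for $\alpha-C\theta$, and $B_6^\alpha=B^\alpha_{6,\infty}\subset C^{\alpha-1/2}$. Let $Q=\nabla K*\nabla X_1$ and $\tau_0=\mathsf\Pi(\nabla X_1,Q)$. By parity, $\tau_0$ and $\tau_3$ are centred. We claim uniform moment bounds for
\[
\tau_0\in C^{0-},\qquad\tau_2\in C^{-1-},\qquad\tau_3\in C^{-\frac12-},\qquad\tau_4\in C^{0-}.
\]

As in \cite{LOTT}, we use the Gaussian Poincar\'e inequality, here on each Littlewood--Paley block. It suffices to bound, in the same spaces and uniformly, the derivatives in unit directions of $L^2$. We denote them by a dot. We have $\nabla X_1\in C^{-1/2-}$ and $\nabla\dot X_1\in H^{1-}\subset B_6^{0-}$. The paraproduct and commutator estimates \cite{GIP,PT} give, successively,
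\begin{align*}
&\dot\tau_0\in H^{\frac32-}\subset C^{0-},&&\dot\tau_2\in2\sP_{\nabla\dot X_1}\nabla X_1+H^{\frac12-}\subset C^{-1-},\\
&\nabla\dot X_2\in2\sP_{\nabla\dot X_1}Q+H^{\frac32-}\subset B_6^{\frac12-},&&\mathsf\Pi(\nabla X_1,\nabla\dot X_2)\in2\tau_0\nabla\dot X_1+H^{1-}\subset B_6^{0-},\\
&\dot\tau_3\in\sP_{\nabla\dot X_2}\nabla X_1+B_6^{0-}\subset C^{-\frac12-},&&\nabla\dot X_3\in2\sP_{\nabla\dot X_2}Q+B_6^{1-}.
\end{align*}
Finally $\dot\tau_4\in2\nabla X_2\cdot\nabla\dot X_2+4\tau_0\nabla\dot X_2+B_6^{1/2-}\subset C^{0-}$. This proves the claim.

The choice $\mathsf m=\rho_\eps+\sigma(\rho_{\eps'}-\rho_\eps)$ is allowed for $\eps'\le\eps$ and $|\sigma|\le\eps^{-\theta}$. All the fields are polynomials in $\sigma$ of degree at most four. By Markov's polynomial inequality, their values at $\sigma=0$ and $\sigma=1$ differ by $O(\eps^\theta)$ in every moment. By hypercontractivity, the $n$-th root of the norm of a field of degree $n$ has Gaussian tails.

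The bracket in the definition of $Z_\eps$ belongs to $-2\lambda^4\sP_{\nabla X_3}\nabla X_1+C^{0-}$. By paralinearization, $e^{2X}\in2\lambda\sP_{e^{2X}}X_1+C^{1-}$. The commutator estimate reduces their resonant product to a multiple of $e^{2X}\nabla X_3\cdot\mathsf\Pi(X_1,\nabla X_1)$, and $\mathsf\Pi(X_1,\nabla X_1)=\frac12\nabla\mathsf\Pi(X_1,X_1)\in C^{0-}$. So $Z_\eps$ is a locally Lipschitz function of $(\lambda\zeta,\lambda^2\tau_2,\lambda^3\tau_3,\lambda^4\tau_4)$, vanishing at zero. This gives the stated bounds.

Changing $K$ changes $X_1$ by a smooth function, and $X_2,X_3$ by elements of $C^{3/2-}$. Evaluate the two forms on $e^{X_\eps}v$ for a fixed test function $v$. Both values converge at rate $\eps^\theta$, and they differ by $\|e^{X_\eps}v\|_2^2$ times the difference of the constants. Using two small values of $\lambda$ gives the last assertion.
\end{proof}

\section{Construction and transformation of $\CH$}

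Let $c_\eps=c_\eps^1+c_\eps^2$. We define $\fh$ locally by \eqref{form}, with the limiting coefficients for $\lambda=1$. Another choice of renormalization adds a constant to $\CH$, which changes solutions only by a phase. Shifting $\xi$ by a smooth function $h$ changes $X$ by a $C^1$ function, and hence changes $\CH$ into $\CH+h$.

\begin{proposition}\label{prop:constr}
We have $c_\eps=\int\frac{\rho_\eps*\rho_\eps(x)}{4\pi|x|}\dd x+O(|\log\eps|)$. Moreover, in the notation of Sections \ref{sec:res} and \ref{sec:str}:
\begin{itemize}
\item[(i)] Almost surely, $\fh$ has size $\ell$ on $\R^3$.
\item[(ii)] For every $\kappa>0$, overwhelmingly, all the operators $H_t$ have size $N^\kappa$.
\item[(iii)] Let $n_0$ be large. For each $j$, with probability at least $1-e^{-cN}$, the operator $H^j$ has size $N$, the form $\fh$ has size $N$ on $B(y_j,L/3)$, and their coefficients differ there by at most $N^{-100}$.
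\end{itemize}
\end{proposition}

\begin{proof}
Direct computation gives $c_\eps^1=(\rho_\eps*\rho_\eps,K)+O(1)$. Apply Lemma \ref{lem:stoch} to $K$ and $2K(2\cdot)$. It shows that $c_\eps^1-2c_{2\eps}^1$ and $c_\eps^2-c_{2\eps}^2$ converge at rate $\eps^\theta$. Telescoping gives $c_\eps^2=O(|\log\eps|)$. It also shows that, for dyadic $r\in[\eps,1]$, the constant $c_\eps-r^{-1}c^1_{\eps/r}-c^2_{\eps/r}$ is $O(1/r)$ and lies within $O(r^{-1}(\eps/r)^\theta)$ of its limit.

The field $r^2\xi(r\cdot)$ has the law of $r^{1/2}\xi$. We apply Lemma \ref{lem:stoch} at scale $r$ with $\lambda=r^{1/2}$. On each ball of radius $r$, it gives a representation \eqref{form} with a field $X^r$ such that
\begin{equation}\label{scale}
\|X^r(r\cdot)\|_{C^{1/2-\kappa}}+r|\mathsf b|+r^2|\mathsf c|\les r^{1/2}\Xi+r ,
\end{equation}
provided $r^{1/2}\Xi\le1$. This condition fails with probability $O(e^{-c/r})$.

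Taking $r=1/N$ and a union bound proves (iii). For (ii), take $r\asymp N^{-\kappa}$ and $\lambda=(tr)^{1/2}$, with $t$ in a fine grid. Between grid times, the potential changes by $O(1)$.

For (i), the region $\{\ell\le c'/r\}$ is covered by $O(r^{-3}e^{3c'/r})$ balls of radius $r$. If $c'$ is small, the Borel--Cantelli lemma shows that, for all small $r$, the form has size $1/r$ on this region and $|\nabla(X^r-X^{r/2})|\les1/r$. Glue the fields $X^r$ with a partition of unity subordinate to the regions $\ell\asymp c'/r$. Changing $X$ by a bounded function with gradient $O(\ell)$ preserves \eqref{form} and its bounds. For the glued field $X$, the distribution $\mathsf c-\nabla\cdot\mathsf b$ does not depend on the local representation. So the same partition of unity glues $\mathsf b$ and $\mathsf c$, with an additional term $O(\ell)$ in $\mathsf c$.
\end{proof}

\end{document}
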